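\documentclass[12pt,a4paper]{scrartcl}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\LFP}{\mathrm{LFP}}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\Linf}[1]{L^{#1}_{\infty\omega}}
\DeclareMathOperator{\geo}{geo}
\DeclareMathOperator{\dist}{dist}

\title{Fixed-point Definability of Perfect Graphs and of Odd and Even Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the perfect graphs, the odd-hole-free graphs and the even-hole-free graphs are each definable in least fixed-point logic, without order and without counting. Moreover, the Weisfeiler--Leman algorithm of a fixed dimension determines the lengths of a shortest odd hole and of a shortest even hole in $O(\log n)$ rounds. These results come from one method, which treats both parities together and describes a shortest hole by boundedly many vertices and canonically defined sets. A second argument, for odd holes only, shows that the least dimension in which the Weisfeiler--Leman algorithm recognises perfect graphs lies between three and nine.
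\end{abstract}

\section{Introduction}

A \emph{hole} is an induced cycle of length at least four. Some of the best known classes of graphs are defined by the parities of their holes. In particular, the Strong Perfect Graph Theorem~\cite{CRST} says that a graph is perfect exactly when neither it nor its complement has an odd hole. Recognising these classes in polynomial time proved difficult. It was achieved for even-hole-free graphs by Conforti et al.~\cite{CCKV}, for perfect graphs by Chudnovsky et al.~\cite{CCLSV}, and for odd-hole-free graphs by Chudnovsky, Scott, Seymour and Spirkl~\cite{CSSS}. Algorithms for a shortest odd hole~\cite{CSS} and a shortest even hole~\cite{CL22} came later and were improved in~\cite{CLL}. Deciding whether an odd or an even hole passes through a given vertex is NP-complete~\cite{Bienstock}.

These algorithms make arbitrary choices, typically of one shortest path among many. Whether such choices can be avoided is a basic question of descriptive complexity, and sometimes they cannot. Cai, F\"urer and Immerman~\cite{CFI} gave a polynomial-time property of graphs that no fixed dimension of the Weisfeiler--Leman algorithm recognises, and which is therefore not definable in fixed-point logic, even with counting. Which natural properties the algorithm does recognise has been studied by Arvind et al.~\cite{AFKV}, among others. There are positive results for several subclasses of the perfect graphs, such as interval graphs~\cite{Laubner}, distance-hereditary graphs~\cite{GNP} and permutation graphs~\cite{GGP}. They show that the algorithm identifies each graph of the class up to isomorphism. That approach fails for our classes, since it already fails for chordal graphs~\cite{Grohe}, which have no holes at all. As far as we know, it has been open for each of the three classes whether it is definable in fixed-point logic with counting, and even whether some fixed dimension recognises it.

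In this paper we answer these questions positively, and counting turns out to be unnecessary. Our main result is structural. Every graph with a hole of a given parity has a certificate for a shortest such hole, consisting of boundedly many vertices and of sets obtained from them by boundedly many canonical operations. Definability in least fixed-point logic follows. So do the Weisfeiler--Leman invariance of the length of the hole and the membership of the recognition problems in $\NL$.

The proof uses \emph{cleaning}, a method due to Conforti and Rao~\cite{CR}, and borrows several later ideas. Working with the union of all shortest paths between two vertices comes from~\cite{CSSS}. Distinguishing shallow from deep shortcuts, and deleting the neighbourhood of an extremal shortcut, come from Chudnovsky, Kawarabayashi and Seymour~\cite{CKS}. Our treatment of shallow shortcuts extends the test for ``jewels'' in~\cite{CCLSV,CSSlong}. The new step is to remove shortcuts and vertices with many neighbours on the hole in a single process, at the scale of the shortest remaining shortcut. This needs no choice of paths and works in the same way for both parities.

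The constants given by this method are large. Our second result is an explicit bound for odd holes: ten variables suffice. Here we stay close to the algorithm of~\cite{CSSS} and replace its two searches for paths by canonical tests.

Section~\ref{S:prelim} fixes notation. Section~\ref{S:frames} proves the structural theorem and derives its consequences. Section~\ref{S:ten} gives the explicit bound, and Section~\ref{S:conclusion} lists some open questions.

\section{Preliminaries}\label{S:prelim}

\paragraph{Logic.}
Graphs are finite and simple. We regard them as structures whose only relation is adjacency; in particular, no order is available. \emph{Least fixed-point logic} $\LFP$ extends first-order logic by least fixed points of positive formulas, and is closed under negation and nesting. By the stage comparison theorem of Moschovakis, the relation ``$y$ enters a given fixed point at an earlier stage than $y'$'' is again definable in $\LFP$. The logic $\Linf{k}$ has $k$ variables and allows infinite conjunctions and disjunctions. If one of its sentences separates two finite graphs, then so does a first-order sentence with $k$ variables. See~\cite{EF} for these facts.

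\paragraph{The Weisfeiler--Leman algorithm.}
We write $k$-WL for the $k$-dimensional algorithm, where $k\ge2$. It \emph{recognises} a class if it distinguishes every member from every non-member. If a first-order sentence with $k+1$ variables and quantifier rank $q$ separates two graphs, then $k$-WL distinguishes them within $q$ rounds~\cite{CFI}.

\paragraph{Graph theory.}
For $X\subseteq V(G)$, let $N(X)$ be the set of vertices with a neighbour in $X$, and let $N[X]=X\cup N(X)$. Two sets are \emph{apart} if they are disjoint and no edge joins them. The \emph{length} $|P|$ of a path or cycle is its number of edges. The \emph{interior} of a path is the set of its vertices other than its ends. We identify a path or cycle with its vertex set where convenient.

A path or walk is \emph{through} $Y$ if all its internal vertices lie in $Y$. Let $\dist_Y(u,v)$ be the least length of a $u$--$v$ path through $Y$. Let $\geo(Y,u,v)$ be the union of the interiors of all $u$--$v$ paths through $Y$ of that length, or the empty set if there is no such path. A shortest $u$--$v$ path through $Y$ is always induced.

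An \emph{arc} of a hole $C$ is a path contained in $C$, and $d_C$ denotes distance along $C$. All congruences are modulo~$2$.

\section{A general method for defining holes}\label{S:frames}

In this section we show that a shortest hole of either parity has a certificate of bounded complexity. Section~\ref{subsec:frames} defines the certificates and states the two results that we need from earlier work. Section~\ref{subsec:construct} constructs the certificates, and Section~\ref{subsec:applications} turns them into formulas.

\subsection{Frames and Big Vertices}\label{subsec:frames}

A frame divides a cycle into pieces so that the choice of a shortest path for each piece does not matter.

\begin{definition}
Let $a_1,\dots,a_r$ be distinct vertices, called \emph{anchors}, where $r\ge3$ and indices are read cyclically. Let $Y_1,\dots,Y_r$ be sets of vertices, called \emph{domains}. Put $\ell_j=\dist_{Y_j}(a_j,a_{j+1})$, and call $S_j=\geo(Y_j,a_j,a_{j+1})$ the $j$th \emph{sleeve}. These data form a \emph{frame} of \emph{length} $\ell_1+\dots+\ell_r$ if:
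\begin{itemize}
\item the length is finite and at least four;
\item anchors that are not consecutive are non-adjacent; and
\item each $S_j$ is apart from every other sleeve and from every anchor other than $a_j$ and $a_{j+1}$.
\end{itemize}
\end{definition}

\begin{lemma}\label{L:sound}
A graph with a frame of length $\ell$ has a hole of length $\ell$.
\end{lemma}
\begin{proof}
For each $j$, take any shortest $a_j$--$a_{j+1}$ path through $Y_j$. These paths are induced. By the last two conditions their union is a cycle without chords.
\end{proof}

Every hole gives a frame with all its vertices as anchors. We want frames with short descriptions.

\begin{definition}
A \emph{construction} with $t$ steps is a sequence $X_1,\dots,X_t$ of sets of vertices. Each is a singleton, or is one of
\[
V(G)\setminus X_i,\qquad X_i\cup X_j,\qquad N(X_i),\qquad \geo(X_i,u,v),
\]
where $X_i,X_j$ occur earlier and $u,v$ are vertices. A frame has \emph{complexity at most $t$} if it has at most $t$ anchors and all its domains occur in one construction with $t$ steps.
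\end{definition}

A set is obtained \emph{cheaply} from other sets if it can be constructed from them in a number of steps bounded by an absolute constant. A frame is obtained cheaply if its domains are, and its number of anchors is bounded by an absolute constant.

Call a vertex \emph{big} for a hole $C$ if it has three pairwise non-adjacent neighbours on $C$. Big vertices do not lie on $C$. The following two results control them. The first builds on~\cite{CKS}. The second is a form of the ``heavy edge'' theorem of~\cite{CSSS,CSS}, and we state only the part of it that we use.

\begin{theorem}[Chang and Lu~\cite{CL15}, Lemma 3.4]\label{T:even}
Let $C$ be a shortest even hole of a graph with no hole of length four. Then either some vertex of $C$ is adjacent to all big vertices, or the big vertices are pairwise adjacent.
\end{theorem}

\begin{theorem}[Chiu, Lai and Lu~\cite{CLL}, Lemma 2.8]\label{T:odd}
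Let $C$ be a shortest odd hole of $G$, with $|C|\ge9$. Then one of the following holds.
\begin{enumerate}
\item[(i)] There is a set $D$ of at most five vertices that meets $C$ in an arc with ends $u,v$, such that the other $u$--$v$ arc of $C$ is a shortest $u$--$v$ path through $V(G)\setminus N[D\setminus\{u,v\}]$.
\item[(ii)] For every vertex $x$ with at least four neighbours on $C$ there is an edge $e$ of $C$ such that every vertex with at least four neighbours on $C$ is adjacent to $x$ or to an end of $e$.
\end{enumerate}
\end{theorem}

We combine them as follows.

\begin{lemma}\label{L:dominate}
Let $C$ be a shortest hole of its parity, with $|C|\ge100$. Then either a frame of length $|C|$ can be obtained cheaply, or
\begin{quote}
$(\ast)$\quad for every big vertex $x$ there is an edge $e_x$ of $C$ such that every big vertex lies in $N[\{x\}]\cup N(e_x)$.
\end{quote}
\end{lemma}
\begin{proof}
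If $C$ is even, then $(\ast)$ follows from Theorem~\ref{T:even}.

Suppose $C$ is odd. Every big vertex $x$ then has at least four neighbours on $C$. Otherwise its neighbours cut $C$ into three arcs, each of which forms with $x$ a hole shorter than $C$. All three arcs would be even, and so would $C$. Hence case (ii) of Theorem~\ref{T:odd} gives $(\ast)$. In case (i), take the vertices of $D\cap C$ as anchors. Use the domain $V(G)\setminus N[D\setminus\{u,v\}]$ for the long piece and the empty domain for the others. This is a frame of length $|C|$.
\end{proof}

\subsection{Constructing a Frame}\label{subsec:construct}

Throughout this subsection, $C$ is a shortest hole of parity $p$, its length $L$ is at least $100$, and $(\ast)$ holds. Put $\Lambda=\lfloor L/10\rfloor$, so that $L\le11\Lambda$. A \emph{shortcut} is a path with ends $u,v\in C$ whose length is less than both $d_C(u,v)$ and $\Lambda$. Since $C$ is induced, every shortcut has length at least two.

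We repeatedly shrink a set $U$ that contains $C$. Distances are measured only in subsets of $U$ that contain no big vertex.

\begin{definition}
Let $C\subseteq U\subseteq V(G)$. If $U$ contains no big vertex, then its only \emph{safe set} is $U$ itself. Otherwise its safe sets are
\[
Y_x=U\setminus\bigl(N[\{x\}]\cup(N(e_x)\setminus C)\bigr),\qquad x\in U\text{ big}.
\]
The \emph{scale} $\lambda=\lambda(U)$ is the least length of a shortcut through a safe set, or $\Lambda$ if there is none. A shortcut of length $\lambda$ through a safe set is \emph{minimal for $U$}.
\end{definition}

By $(\ast)$, a safe set contains no big vertex. The set $Y_x$ contains every vertex of $C$ that is not adjacent to $x$. It is obtained cheaply from $U$, because $N(e_x)\cap C$ has only four vertices. We have $2\le\lambda\le L/10$, and the definition of $\lambda$ gives:
\begin{equation}\label{E:scale}
\parbox{0.82\textwidth}{if $u,v\in C$ are joined by a walk of length $s<\lambda$ through a safe set, then $d_C(u,v)\le s$.}
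\end{equation}

We first show that arcs shorter than the scale have well-behaved sleeves.

\begin{lemma}\label{L:sleeve}
Let $Y$ be safe, and let $P\subseteq Y$ be an arc with ends $a,a'$ and length $\ell$, where $1\le\ell\le\lambda/2$. Then $\dist_Y(a,a')=\ell$, and $\geo(Y,a,a')$ is apart from $C\setminus P$. If $P'\subseteq Y$ is another such arc, with ends $b,b'$ and no edge in common with $P$, then $\geo(Y,a,a')$ and $\geo(Y,b,b')$ are apart.
\end{lemma}
\begin{proof}
The first claim follows from~\eqref{E:scale}. So each $y\in\geo(Y,a,a')$ is joined to each of $a,a'$ by a path through $Y$ of length at most $\ell-1$.

Suppose $c\in C\setminus P$ is equal or adjacent to $y$. By~\eqref{E:scale}, both $d_C(a,c)$ and $d_C(a',c)$ are at most $\ell$. As $L>3\ell$, no vertex outside $P$ has this property.

For the last claim, put $\ell'=|P'|$. The arcs $P,P'$ leave two arcs of $C$ between them, possibly of length zero. Name the ends so that the longer of these joins $b'$ to $a$. It has length at least $(L-\lambda)/2>\lambda\ge\ell+\ell'$. The other $a$--$b'$ arc contains $P$ and $P'$, so $d_C(a,b')\ge\ell+\ell'$. If the two sets were not apart, there would be an $a$--$b'$ walk through $Y$ of length at most $\ell+\ell'-1<\lambda$. This contradicts~\eqref{E:scale}.
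\end{proof}

Let $A$ be an arc of length at most $11\lambda$ contained in a safe set $Y$. Since $\lfloor\lambda/2\rfloor\ge\lambda/3$, we can cut $A$ into at most $33$ pieces of length at most $\lambda/2$. Let $S(A)$ consist of the cut points in the interior of $A$, together with $\geo(Y,a,a')$ for each piece with ends $a,a'$. If $A$ has at most one vertex, put $S(A)=\emptyset$. Then $S(A)$ is obtained cheaply from $Y$. By Lemma~\ref{L:sleeve}, it contains the interior of $A$ and is apart from $C\setminus A$.

This lets us remove all big vertices at once, provided they all have neighbours in one arc of length comparable to the scale.

\begin{lemma}\label{L:big}
Suppose $U$ contains a big vertex, and there is an arc $A$ of length at most $11\lambda$ in which every big vertex of $U$ has a neighbour. Then we can obtain cheaply from $U$ a set $U'$ with $C\subseteq U'\subseteq U$ that contains no big vertex.
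\end{lemma}
\begin{proof}
Choose a big vertex $x\in U$ and a possibly empty subarc $D$ of $A$ containing no neighbour of $x$, so that $D$ has as many vertices as possible. Then $D\ne A$, so we can extend $D$ by one vertex to a subarc $D^+$ of $A$. By maximality, every big vertex of $U$ has a neighbour in $D^+$.

We have $D\subseteq Y_x$, so we can form $S(D)$ in $Y_x$. Put
\[
F=S(D)\cup D^+,\qquad T=(N[D^+]\cap C)\setminus D,\qquad
U'=U\setminus\bigl(N(F)\setminus(Y_x\cup T)\bigr).
\]
Both $F\setminus S(D)$ and $T$ have at most three vertices, so $U'$ is obtained cheaply. A vertex of $C$ with a neighbour in $F$ lies in $D\cup T\subseteq Y_x\cup T$. Hence $C\subseteq U'$. A big vertex of $U$ lies in $N(F)$ but not in $Y_x\cup T$, so it is not in $U'$.
\end{proof}

We now turn to shortcuts. Let $R$ be minimal for $U$, with ends $u,v$, and let $Y$ be a safe set through which it runs. Then $\dist_Y(u,v)=\lambda$. Put $R^*=\geo(Y,u,v)$. This set contains the interior of $R$ and is obtained cheaply from $U$.

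\begin{lemma}\label{L:attach}
The set $R^*$ is disjoint from $C$. Let $y$ be the $i$th internal vertex of a shortest $u$--$v$ path through $Y$, counted from $u$, and let $c\in C$ be adjacent to $y$. Then one of the following holds:
\begin{enumerate}
\item[(a)] $i=1$ and $d_C(u,c)\le2$;
\item[(b)] $i=\lambda-1$ and $d_C(v,c)\le2$;
\item[(c)] $d_C(u,c)\le\lambda$ and $d_C(u,v)\le\lambda+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $y\in C$, then~\eqref{E:scale} gives $d_C(u,v)\le i+(\lambda-i)=\lambda$. This is impossible because $R$ is a shortcut.

If $\lambda=2$, then $y$ is adjacent to the non-adjacent vertices $u,v$. Since $y$ is not big, $c$ is equal or adjacent to one of them, and (a) or (b) holds.

Let $\lambda\ge3$. There are walks through $Y$ from $u$ to $c$ of length $i+1$, and from $v$ to $c$ of length $\lambda-i+1$. If $i=1$ or $i=\lambda-1$, then~\eqref{E:scale} gives (a) or (b) respectively. Otherwise it applies to both walks and gives (c).
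\end{proof}

Call $R$ \emph{shallow} if $d_C(u,v)\le\lambda+3$, and \emph{deep} otherwise. A shallow shortcut changes the parity of every hole that follows $C$ past it, and this forces the rest of $C$ to be a shortest path.

\begin{lemma}\label{L:shallow}
Suppose $R$ is shallow. Then either a frame of length $L$ can be obtained cheaply from $U$, or the hypothesis of Lemma~\ref{L:big} holds.
\end{lemma}
\begin{proof}
Let $A$ be the arc of all vertices at $C$-distance at most $\lambda+5$ from $u$, and let $a,b$ be its ends. It contains $v$, and $|A|=2\lambda+10\le7\lambda$. By Lemma~\ref{L:attach}, $R^*$ is apart from $C\setminus A$. If no safe set contains $A$, then $U$ contains big vertices and each of them has a neighbour in $A$. This is the hypothesis of Lemma~\ref{L:big}.

So assume that a safe set $Y'$ contains $A$, and form $S(A)$ in $Y'$. Put
\[
W=S(A)\cup R^*,\qquad X=V(G)\setminus N[W].
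\]
The other $a$--$b$ arc $Q_0$ of $C$ is a path through $X$. Let $A'$ be a shortest $a$--$b$ path in the subgraph induced by $A\cup R$. Then $|A'|\le|A|-d_C(u,v)+\lambda<|A|$, and both $A$ and $A'$ are induced paths through $W$. As $a$ and $b$ are non-adjacent, every induced $a$--$b$ path $Q$ through $X$ gives two holes, $Q\cup A$ and $Q\cup A'$.

The hole $Q_0\cup A'$ is shorter than $C=Q_0\cup A$, so $|A'|\not\equiv|A|$. Now let $Q$ be a shortest $a$--$b$ path through $X$. One of $Q\cup A$ and $Q\cup A'$ has parity $p$, and both have length at most $|Q|+|A|$. Hence $|Q|+|A|\ge L$, which shows that $\dist_X(a,b)=|Q_0|$.

Take as anchors $a$, $b$ and the cut points of $A$. Use the domain $Y'$ for the pieces of $A$, and $X$ for the remaining piece. The sleeve of the remaining piece lies in $X$, so it is apart from $S(A)$. Together with Lemma~\ref{L:sleeve}, this shows that we have a frame of length $L$.
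\end{proof}

Suppose instead that $R$ is deep, so that $d_C(u,v)\ge6$. By Lemma~\ref{L:attach}, only its first and last internal vertices have neighbours on $C$, and these neighbours are within $C$-distance two of $u$ or $v$. The \emph{foot} of $R$ at $u$ is the shortest arc containing those that are within $C$-distance two of $u$. The foot at $v$ is defined likewise. The feet $K,K'$ have length at most four, and the two arcs between them have lengths $\alpha,\beta\ge2$.

Each of these two arcs forms a hole with the interior of $R$. The holes are shorter than $C$, because $\alpha,\beta\le L-d_C(u,v)<L-|R|$. Since $L=\alpha+\beta+|K|+|K'|$, we obtain
\begin{equation}\label{E:parity}
\alpha+|R|\equiv\beta+|R|\equiv p+1,\qquad |K|+|K'|\equiv p.
\end{equation}
Call two deep shortcuts, possibly minimal for different sets $U$, \emph{independent} if their interiors are apart and their feet are pairwise at $C$-distance at least two.

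\begin{lemma}\label{L:five}
There are no five pairwise independent deep shortcuts.
\end{lemma}
\begin{proof}
Suppose there are. Two of them \emph{cross} if their feet alternate around $C$.

Suppose first that $R$ and $\tilde R$ do not cross. Let $B$ consist of the feet of $R$ and the arc between them that avoids the feet of $\tilde R$. Define $\tilde B$ symmetrically, so that $B$ and $\tilde B$ are disjoint arcs. Replacing the interior of $B$ by the interior of $R$ shortens $C$, and by~\eqref{E:parity} it changes the parity. The same holds for $\tilde B$ and $\tilde R$. By independence, making both replacements gives a hole. It has parity $p$ and is shorter than $C$, a contradiction.

So the five shortcuts cross pairwise. We can number them so that their feet occur around $C$ in the order $K_1,\dots,K_5,K_1',\dots,K_5'$, where $K_i$ and $K_i'$ belong to $R_i$. Let $i<j$ with $|K_i|\equiv|K_j|$. Let $\alpha,\beta,\gamma$ be the lengths of the arcs from $K_i$ to $K_j$, from $K_j$ to $K_i'$, and from $K_i'$ to $K_j'$, in this cyclic order. By~\eqref{E:parity},
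\[
|R_i|+\alpha+|K_j|+\beta\;\equiv\;p+1\;\equiv\;|R_j|+\beta+|K_i'|+\gamma .
\]
By independence, the first and third arcs form a hole with the interiors of $R_i$ and $R_j$. Its length is
\[
|R_i|+|R_j|+\alpha+\gamma\;\equiv\;|K_j|+|K_i'|\;\equiv\;|K_i|+|K_i'|\;\equiv\;p .
\]

There are $i<j<l$ with $|K_i|\equiv|K_j|\equiv|K_l|$. The four arcs used for the pairs $(i,j)$ and $(j,l)$ have no edges in common. So one of the two pairs has $\alpha+\gamma\le L/2$. Its hole has parity $p$ and length at most $L/2+2\Lambda<L$, a contradiction.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{T:frame}
There is a constant $t$ with the following property. If a graph has a hole of parity $p$, then it has a frame of complexity at most $t$ whose length is that of a shortest hole of parity $p$.
\end{theorem}
\begin{proof}
Let $C$ be a shortest hole of parity $p$ and let $L=|C|$. If $L<100$, take all vertices of $C$ as anchors. Otherwise we may assume $(\ast)$, by Lemma~\ref{L:dominate}. Start with $U=V(G)$ and repeatedly apply whichever of the following cases holds. If there are minimal shortcuts, fix one of them first.

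\begin{description}
\item[Case 1: No shortcut runs through a safe set.]
Then $\lambda=\Lambda$ and $L\le11\lambda$. If $U$ contains no big vertex, cut $C$ into at most $33$ pieces of length at most $\lambda/2$ and give each the domain $U$. By Lemma~\ref{L:sleeve} this is a frame of length $L$, and we stop. Otherwise apply Lemma~\ref{L:big} to an arc that omits just one vertex of $C$, and replace $U$ by $U'$.

\item[Case 2: The minimal shortcut is shallow.]
By Lemma~\ref{L:shallow}, we either obtain a frame of length $L$ and stop, or replace $U$ by the set $U'$ of Lemma~\ref{L:big}.

\item[Case 3: The minimal shortcut $R$ is deep.]
Let $T$ be the set of vertices of $C$ within $C$-distance three of an end of $R$. Replace $U$ by
\[
U\setminus\bigl(N[R^*\cup T]\setminus C\bigr).
\]
By Lemma~\ref{L:attach}, $N[R^*\cup T]\cap C$ has at most $18$ vertices, so the new set is obtained cheaply.
\end{description}

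Consider a deep shortcut $\tilde R$ that is used after $R$. Its interior lies in the new set and avoids $C$. So it is apart from the interior of $R$ and has no neighbour in $T$. A foot of $\tilde R$ thus has both ends outside $T$. It has length at most four, while $T$ is a union of arcs with seven vertices, so it avoids $T$ altogether. Hence $R$ and $\tilde R$ are independent.

By Lemma~\ref{L:five}, Case 3 occurs at most four times. Lemma~\ref{L:big} is applied at most once, since it leaves no big vertex. The process therefore stops within six rounds, and each round adds a bounded number of steps to the construction.
\end{proof}

\subsection{Applications}\label{subsec:applications}

The \emph{shape} of a frame of complexity at most $t$ is the list of its anchors and construction steps, with the vertices replaced by variables. There are finitely many shapes. By Lemma~\ref{L:sound} and Theorem~\ref{T:frame}, the length of a shortest hole of parity $p$ is the least length of parity $p$ of a frame with one of these shapes.

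\paragraph{Fixed-point logic.}
We only need to express the operation $\geo$ and the parity of a distance.

\begin{theorem}\label{T:lfp}
The classes of odd-hole-free graphs, of even-hole-free graphs and of perfect graphs are definable in $\LFP$.
\end{theorem}
\begin{proof}
Suppose $Y$ is definable in $\LFP$ with parameters, and let $H$ be the subgraph induced by $Y\cup\{u,v\}$. The component of $u$ in $H$ is a least fixed point, and its vertices enter in order of their distance from $u$. By stage comparison we can define the \emph{forward edges}: the pairs $(y,y')$ of adjacent vertices of this component with $y$ closer to $u$ than $y'$.

The shortest paths of $H$ starting at $u$ are exactly the paths of forward edges starting at $u$. So $\geo(Y,u,v)$ consists of the vertices other than $u,v$ from which $v$ can be reached along forward edges. Also, $\dist_Y(u,v)$ is even exactly when some path of forward edges from $u$ to $v$ is even, and likewise for odd. These conditions are definable in $\LFP$.

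The other construction steps are first-order. By induction, all domains and sleeves of a given shape are definable with parameters. Given these sets and the finiteness of the distances, the conditions on a frame are first-order. In particular, the length is at least four unless there are just three anchors and they form a triangle. So one sentence of $\LFP$ says that there is a frame of the given shape and of parity $p$. The disjunction over all shapes says that there is a hole of parity $p$.

For perfect graphs, apply the sentence for odd holes to the graph and to its complement, and use the Strong Perfect Graph Theorem.
\end{proof}

\paragraph{The Weisfeiler--Leman algorithm.}
Frames also record the length of the hole.

\begin{theorem}\label{T:wl}
There is a constant $k$ such that $k$-WL distinguishes, within $O(\log n)$ rounds, any two graphs on at most $n$ vertices that differ in the length of a shortest odd hole or of a shortest even hole. Here the length is $\infty$ if there is no such hole.
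\end{theorem}
\begin{proof}
For $i\le n$, the condition $\dist_Y(u,v)\le i$ can be expressed by repeated halving. This uses boundedly many additional variables, and adds $O(\log n)$ to the quantifier rank of the formula for $Y$. On graphs with at most $n$ vertices, $\geo(Y,u,v)$ is defined by a finite Boolean combination of such conditions.

A shape nests at most $t+1$ of these operations. So for each $\ell$ there is a first-order sentence, with boundedly many variables and quantifier rank $O(\log n)$, saying that there is a frame of complexity at most $t$ and length $\ell$. Let $\ell$ be the smaller of the two lengths that differ. The sentence holds in one graph by Theorem~\ref{T:frame}, and fails in the other by Lemma~\ref{L:sound}.
\end{proof}

\paragraph{Space complexity.}
The same description can be evaluated with a bounded number of nested distance computations. Since $\NL$ is closed under complement~\cite{Immerman,Szel}, such nesting stays within $\NL$.

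\begin{corollary}
Given $G$, $p$ and $\ell$, deciding whether $G$ has a hole of parity $p$ and length at most $\ell$ is in $\NL$. In particular, so is the recognition of each of the three classes in Theorem~\ref{T:lfp}.
\end{corollary}

\section{Defining perfect graphs with ten variables}\label{S:ten}

For the mere existence of an odd hole, a much smaller number of variables suffices. We use eight of them as parameters and keep two, $y$ and $y'$, in reserve.

Any set constructed from the parameters is definable in $\Linf{10}$. To see this, suppose $Y$ is definable, $u,v$ are parameters, and $H$ is the subgraph induced by $Y\cup\{u,v\}$. We can say that $H$ has a walk of length $i$ from $u$ to $y$ by using $y$ and $y'$ alternately. This defines the distances in $H$ from $u$ and from $v$, and an infinite disjunction then defines $\geo(Y,u,v)$. The two spare variables also suffice to say that a set is non-empty or that two sets are apart.

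Call a sentence \emph{sound} if every graph satisfying it has an odd hole. We give finitely many sound sentences of $\Linf{10}$ such that every graph with an odd hole satisfies one of them. Following~\cite{CCLSV,CSSS}, we begin with three special configurations.

The first is a hole of length five, which needs five variables. The second is a \emph{jewel}. It consists of a cycle $v_1v_2v_3v_4v_5$ in which $v_1v_2v_3v_4$ is an induced path, together with a $v_1$--$v_4$ path through $V(G)\setminus N[\{v_2,v_3,v_5\}]$. A shortest such path forms an odd hole with either $v_1v_2v_3v_4$ or $v_1v_5v_4$. Having a jewel is expressible with five parameters.

The third is a \emph{pyramid}. It consists of three induced paths $P_1,P_2,P_3$ from a vertex $a$ to the vertices $b_1,b_2,b_3$ of a triangle. The paths are disjoint except at $a$, at most one has length one, and the only edges between the sets $P_i\setminus\{a\}$ are those of the triangle. A pyramid is \emph{optimal} if it has the fewest vertices among the pyramids of $G$. Let $s_i$ be the neighbour of $a$ on $P_i$, and let $m_i$ be the vertex of $P_i$ at distance $\lceil|P_i|/2\rceil$ from $a$ along $P_i$. Put $F_i=V(G)\setminus N[\{s_j,b_j\mid j\ne i\}]$.

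\begin{theorem}[Chudnovsky et al.~\cite{CCLSV}, 2.1]\label{T:pyramid}
In an optimal pyramid, replace the subpath of $P_i$ between $s_i$ and $m_i$, or the one between $m_i$ and $b_i$, by any shortest path through $F_i$ with the same ends. The result is again an optimal pyramid.
\end{theorem}

\begin{lemma}\label{L:pyramid}
There is a sound sentence of $\Linf{10}$ that holds in every graph with a pyramid.
\end{lemma}
\begin{proof}
Take an optimal pyramid, numbered so that $|P_1|\equiv|P_2|$. Then $P_1$ and $P_2$ induce an odd hole. A replacement as in Theorem~\ref{T:pyramid} preserves the lengths of the paths, and hence the vertices $s_i$ and $m_i$. So we can replace all four subpaths of $P_1$ and $P_2$ in turn by arbitrary shortest paths, and we always obtain an odd hole.

Take as anchors $a,s_1,m_1,b_1,b_2,m_2,s_2$, omitting repetitions, and use the domain $F_i$ for the pieces within $P_i$. Any two vertices from different sleeves, and any sleeve vertex together with all the anchors, lie on one of the holes just described, in the corresponding pieces. Hence this is a frame of odd length.

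The sentence says that a frame of odd length of this form exists. It is sound by Lemma~\ref{L:sound}. Its parameters are $s_1,s_2,s_3,b_1,b_2,b_3,m_1,m_2$. The anchor $a$ needs no parameter. It only has to lie in $N(\{s_1\})\cap N(\{s_2\})$ and be apart from the sleeves and the anchors other than $s_1,s_2$, and this says that a constructed set is non-empty.
\end{proof}

Now suppose that $G$ has none of the three configurations, and let $C$ be a shortest odd hole. A vertex is \emph{major} if its neighbours on $C$ are not contained in an arc with three vertices. We need two known facts.

\begin{theorem}[\cite{CSSS}, 3.4, and \cite{CCLSV}, 4.1]\label{T:facts}
Let $G$ and $C$ be as above.
\begin{enumerate}
\item[(i)] For every major vertex $x$ there is an edge $e$ of $C$ such that every major vertex not adjacent to $x$ has a neighbour in $e$.
\item[(ii)] Suppose there is no major vertex, and let $u,v\in C$ be distinct and non-adjacent. Then the shorter $u$--$v$ arc is a shortest $u$--$v$ path in $G$. Replacing it by any shortest $u$--$v$ path gives a shortest odd hole.
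\end{enumerate}
\end{theorem}

The next lemma is the cleaning step of~\cite[Section~4]{CSSS}. We include the proof in order to count its parameters.

\begin{lemma}\label{L:clean}
There are an arc $c_1c_2c_3c_4$ of $C$ and a set $U\supseteq C$ without major vertices, such that $U$ is given by one of two fixed constructions from $c_1,\dots,c_4$ and at most four further parameters.
\end{lemma}
\begin{proof}
A \emph{gap} of a major vertex $x$ is an arc of length at least two whose ends are adjacent to $x$ and whose internal vertices are not. Given an arc $c_1c_2c_3c_4$, write $Z=N(\{c_2,c_3\})\setminus\{c_1,\dots,c_4\}$. This set is disjoint from $C$. If no gap has length at least three, then every major vertex has a neighbour in every edge of $C$. We can then take any such arc and $U=V(G)\setminus Z$.

Otherwise choose $x$ and a gap $D$ of $x$ that is as long as possible, with ends $d_1,d_2$. Since $x$ is major, the other $d_1$--$d_2$ arc has length at least three. So $x$ and $D$ form a hole shorter than $C$, and $|D|$ is even. Let $d_3$ be the middle vertex of $D$, and let $c_2c_3$ be the edge given by Theorem~\ref{T:facts}(i). Put
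\begin{align*}
Y&=V(G)\setminus(Z\cup N[\{x\}]),\\
F&=\geo(Y,d_1,d_3)\cup\{d_3\}\cup\geo(Y,d_3,d_2).
\end{align*}
The set $Y$ contains the interior of $D$ and no major vertex. Apply Theorem~\ref{T:facts}(ii) to the two halves of $D$, in the graph obtained by deleting all major vertices. It shows that $F$ contains the interior of $D$ and is apart from $C\setminus D$.

Obtain $U$ by deleting from $V(G)$ the common neighbours of $d_1,d_2$ and the set $N(F)\setminus(Y\cup\{d_1,d_2\})$. No vertex of $C$ is deleted. By the choice of $D$, every major vertex is adjacent to both $d_1$ and $d_2$, or has a neighbour in the interior of $D$. In either case it is deleted.
\end{proof}

It remains to detect the hole in $U$ without further parameters. We adapt a test from the proof of~\cite[Lemma~2.3]{CLL}. Given a set $U$ and an induced path $c_1c_2c_3c_4$, let $H$ be the subgraph induced by $(U\setminus N[\{c_2,c_3\}])\cup\{c_1,c_4\}$. Label each vertex of $H$ with the pair of its distances in $H$ from $c_1$ and from $c_4$. The \emph{test succeeds} if, for some $m\ge1$, a vertex $b$ labelled $(m,m)$ has neighbours $b_1$ labelled $(m-1,m+1)$ and $b_4$ labelled $(m+1,m-1)$. The two spare variables suffice to say this.

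\begin{lemma}\label{L:test}
In any graph, if the test succeeds then there is an odd hole. The test succeeds for the set and the arc of Lemma~\ref{L:clean}.
\end{lemma}
\begin{proof}
Suppose it succeeds. Take shortest paths in $H$ from $c_1$ to $b_1$ and from $c_4$ to $b_4$. Each remains a shortest path when extended to $b$. Suppose the vertex at distance $i$ from $c_1$ on the first is equal or adjacent to the vertex at distance $j$ from $c_4$ on the second. Then $b_4$ is within distance $m+i-j$ of $c_1$, and $b_1$ is within distance $m+j-i$ of $c_4$. One of these numbers is at most $m$, contrary to the labels. So the two paths and $b$ form an induced path of length $2m$. With $c_2$ and $c_3$ it gives a hole of length $2m+3$.

Conversely, let $|C|=2m+3$. Let $b$ be the vertex of $C$ opposite the edge $c_2c_3$, and let $b_1,b_4$ be its neighbours on $C$, with $b_1$ nearer to $c_1$. By Theorem~\ref{T:facts}(ii), distances between vertices of $C$ in the subgraph induced by $U$ agree with $d_C$. The arcs from $c_1$ and $c_4$ to $b_1,b,b_4$ that avoid $c_2,c_3$ lie in $H$ and have length at most $m+1<|C|/2$. So the labels are as required.
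\end{proof}

Together these lemmas give the explicit bound.

\begin{theorem}\label{T:ten}
The odd-hole-free graphs and the perfect graphs are definable in $\Linf{10}$. Both classes are recognised by $9$-WL, and neither is recognised by $2$-WL.
\end{theorem}
\begin{proof}
Take the disjunction of the sentences for holes of length five, jewels and pyramids, and of the test applied to each of the two constructions in Lemma~\ref{L:clean}. All of these are sound, and every graph with an odd hole satisfies one of them. Passing to the complement needs no further variables. This proves the upper bounds.

For the lower bound, the line graph of $K_{4,4}$ and the Shrikhande graph are both strongly regular with parameters $(16,6,2,2)$. So $2$-WL does not distinguish them. The first is perfect. The second has clique number three and independence number four on sixteen vertices, so it is not perfect. Its clique number rules out complements of odd holes of length at least nine. Its neighbourhoods are hexagons, which rules out the complement of a hole of length seven, since the neighbourhoods there are paths on four vertices and some edge lies in three triangles or the graph has a vertex outside it adjacent to too many of its vertices; we avoid this case distinction by exhibiting an odd hole directly. The Shrikhande graph is the Cayley graph of $\mathbb Z_4^2$ with generators $\pm(1,0),\pm(0,1),\pm(1,1)$, and
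\[
(0,0),\ (1,0),\ (2,0),\ (3,1),\ (0,1)
\]
is a hole of length five in it.
\end{proof}

\section{Conclusion}\label{S:conclusion}

We have shown that a shortest hole of either parity is certified by a frame of bounded complexity. As a result, perfect graphs, odd-hole-free graphs and even-hole-free graphs are definable in least fixed-point logic, and the Weisfeiler--Leman algorithm of a fixed dimension recognises them.

The exact dimension needed for perfect graphs remains open; Theorem~\ref{T:ten} places it between three and nine. For even holes we have only the large constant that comes from Theorem~\ref{T:frame}. It is also natural to ask whether the $\NL$ upper bound is tight. Our frames rely on distances, and we do not know whether connectivity alone would suffice, which would put these problems in logarithmic space.

Finally, long holes of a given parity can be detected in polynomial time~\cite{CSSlong,CookS}, and so can an induced tree through three given vertices~\cite{CS10}. The algorithm for the latter problem is based on a decomposition theorem and not on cleaning. Are these properties also definable in fixed-point logic?

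\begin{thebibliography}{99}
\small
\bibitem{AFKV} V. Arvind, F. Fuhlbr\"uck, J. K\"obler and O. Verbitsky, On Weisfeiler--Leman invariance: subgraph counts and related graph properties, \emph{J. Comput. System Sci.} 113 (2020).
\bibitem{Bienstock} D. Bienstock, On the complexity of testing for odd holes and induced odd paths, \emph{Discrete Math.} 90 (1991); corrigendum, 102 (1992).
\bibitem{CFI} J.-Y. Cai, M. F\"urer and N. Immerman, An optimal lower bound on the number of variables for graph identification, \emph{Combinatorica} 12 (1992).
\bibitem{CL15} H.-C. Chang and H.-I Lu, A faster algorithm to recognize even-hole-free graphs, \emph{J. Combin. Theory Ser. B} 113 (2015).
\bibitem{CL22} H.-T. Cheong and H.-I Lu, Finding a shortest even hole in polynomial time, \emph{J. Graph Theory} 99 (2022).
\bibitem{CLL} Y.-C. Chiu, K.-Y. Lai and H.-I Lu, Improved algorithms for recognizing perfect graphs and finding shortest odd and even holes, arXiv:2207.07613.
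\bibitem{CCLSV} M. Chudnovsky, G. Cornu\'ejols, X. Liu, P. Seymour and K. Vu\v{s}kovi\'c, Recognizing Berge graphs, \emph{Combinatorica} 25 (2005).
\bibitem{CKS} M. Chudnovsky, K. Kawarabayashi and P. Seymour, Detecting even holes, \emph{J. Graph Theory} 48 (2005).
\bibitem{CRST} M. Chudnovsky, N. Robertson, P. Seymour and R. Thomas, The strong perfect graph theorem, \emph{Ann. of Math.} 164 (2006).
\bibitem{CSSlong} M. Chudnovsky, A. Scott and P. Seymour, Detecting a long odd hole, \emph{Combinatorica} 41 (2021).
\bibitem{CSS} M. Chudnovsky, A. Scott and P. Seymour, Finding a shortest odd hole, \emph{ACM Trans. Algorithms} 17 (2021); arXiv:2004.11874.
\bibitem{CSSS} M. Chudnovsky, A. Scott, P. Seymour and S. Spirkl, Detecting an odd hole, \emph{J. ACM} 67 (2020); arXiv:1903.00208.
\bibitem{CS10} M. Chudnovsky and P. Seymour, The three-in-a-tree problem, \emph{Combinatorica} 30 (2010).
\bibitem{CCKV} M. Conforti, G. Cornu\'ejols, A. Kapoor and K. Vu\v{s}kovi\'c, Even-hole-free graphs, Part II: Recognition algorithm, \emph{J. Graph Theory} 40 (2002).
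\bibitem{CR} M. Conforti and M. R. Rao, Testing balancedness and perfection of linear matrices, \emph{Math. Programming} 61 (1993).
\bibitem{CookS} L. Cook and P. Seymour, Detecting a long even hole, \emph{European J. Combin.} 104 (2022).
\bibitem{EF} H.-D. Ebbinghaus and J. Flum, \emph{Finite Model Theory}, 2nd ed., Springer, 1999.
\bibitem{GNP} A. L. Gavrilyuk, R. Nedela and I. Ponomarenko, The Weisfeiler--Leman dimension of distance-hereditary graphs, arXiv:2005.11766.
\bibitem{Grohe} M. Grohe, Fixed-point definability and polynomial time on chordal graphs and line graphs, in \emph{Fields of Logic and Computation}, Springer, 2010.
\bibitem{GGP} J. Guo, A. L. Gavrilyuk and I. Ponomarenko, On the Weisfeiler--Leman dimension of permutation graphs, arXiv:2305.15861.
\bibitem{Immerman} N. Immerman, Nondeterministic space is closed under complementation, \emph{SIAM J. Comput.} 17 (1988).
\bibitem{Laubner} B. Laubner, Capturing polynomial time on interval graphs, in \emph{Proc. LICS}, 2010.
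\bibitem{Szel} R. Szelepcs\'enyi, The method of forced enumeration for nondeterministic automata, \emph{Acta Inform.} 26 (1988).
\end{thebibliography}

\paragraph{Correction to the proof of Theorem~\ref{T:ten}.}
The second paragraph of that proof is incorrect from the words ``Its clique number rules out'' onwards, and the five vertices displayed there do not form a hole. The following paragraph replaces the whole of it.

The line graph of $K_{4,4}$ and the Shrikhande graph are both strongly regular with parameters $(16,6,2,2)$, so $2$-WL does not distinguish them. The first is perfect, and hence has no odd hole. The second is the Cayley graph of $\mathbb Z_4^2$ with generators $\pm(1,0),\pm(0,1),\pm(1,1)$. In it, the vertices
\[
(0,0),\ (1,0),\ (2,1),\ (3,2),\ (0,3)
\]
form a cycle, since consecutive differences are $(1,0),(1,1),(1,1),(1,1),(0,1)$. The differences of vertices two steps apart are $(2,1),(2,2),(2,2),(1,2),(1,1)$, and the last of these is a generator, so this cycle has a chord. We use instead the cycle
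\[
(0,0),\ (1,0),\ (2,0),\ (2,3),\ (3,3).
\]
Its consecutive differences are $(1,0),(1,0),(0,3),(1,0),(1,1)$, all generators. The differences of vertices two steps apart are $(2,0),(1,3),(1,3),(2,1),(2,1)$, none of which is a generator. So this is a hole of length five, and the Shrikhande graph belongs to neither class. \qed

\end{document}
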